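\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Pw}{\mathcal P}
\newcommand{\bc}{\bar c}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\title[A closed attenuation law for lattice solitary waves]{A closed attenuation law for Toda and FPUT solitary waves in weakly heterogeneous chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study a solitary wave in a Toda or Fermi--Pasta--Ulam--Tsingou chain whose masses or springs carry a frozen heterogeneity of size $\eps$. Perturbation expansions of Garnier and Abdullaev, and of Hupkes, McGinnis, Westdorp, and Wright, predict attenuation on the time scale $\eps^{-2}$. We prove that on this scale the speed and position converge to the solution of a closed deterministic system. The medium may be any bounded sequence with an autocorrelation, so random, periodic, and quasiperiodic chains are covered together. For a Toda soliton of any amplitude the law holds until half of the energy has been radiated, and for heterogeneous masses its rate is explicit. For near-sonic waves of a general chain it holds until a fraction of the energy depending only on the potential has been radiated. In the Toda case we measure speed by the top eigenvalue of the Lax matrix. Its unperturbed drift is zero, and a sum rule prevents the wake, whose energy is of order one, from overtaking the soliton.
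\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{From formal expansions to a closed attenuation law}
We consider an infinite chain with relative displacements $r_n$ and momenta $p_n$. With $u_n=(r_n,p_n)$, its motion is
\begin{equation}\label{eq:chain}
 \dot u=J\big(H'(u)+\eps H_1'(u)\big),\qquad
 (Jf)_n=(f^p_{n+1}-f^p_n,\ f^r_n-f^r_{n-1}),
\end{equation}
where $0<\eps\ll1$ and
\[
 H(u)=\sum_{n\in\Z}\Big(\frac12p_n^2+V(r_n)\Big),\qquad
 H_1(u)=\sum_{n\in\Z}\xi_n\,h(r_n,p_n).
\]
The potential $V$ is smooth, satisfies $V(0)=V'(0)=0$ and $V''(0)=1$, is positive away from $0$, and tends to infinity as $|r|\to\infty$. The Toda potential is $V(r)=e^{-r}-1+r$. The function $h$ is smooth, with $h(0)=0$ and $Dh(0)=0$. The choice $h=p^2/2$ gives masses $(1+\eps\xi_n)^{-1}$, and $h=W(r)$ changes the springs. The sequence $\xi$ does not depend on time, so \eqref{eq:chain} is Hamiltonian.

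For $\eps=0$ there are solitary waves $Q_c(n-ct)$ with speed $c>1$ and energy $E(c)$. We write $Q_{c,X}=(Q_c(n-X))_{n\in\Z}$ and solve \eqref{eq:chain} with
\begin{equation}\label{eq:data}
 u(0)=Q_{c_0,0}.
\end{equation}
Each site crossed by the wave emits radiation of size $\eps$. The wave should therefore lose energy at a rate of order $\eps^2$. Garnier and Abdullaev \cite{GA} derived an effective equation for this loss in the Toda chain with random masses. Hupkes, McGinnis, Westdorp, and Wright \cite{HMWW} derived one for the FPUT chain with random springs. Both derivations are perturbative. The obstacle to a proof is that at time $\eps^{-2}$ the wake is no longer small: it holds a fixed part of the energy and continues to interact with the medium that produced it.

We prove that the motion is governed, in the slow time $s=\eps^2t$, by
\begin{equation}\label{eq:effective}
 \frac{\mathrm d}{\mathrm ds}E(\bc)=-\bc\,\Pw(\bc),\qquad
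 \frac{\mathrm d\bar x}{\mathrm ds}=\bc,\qquad (\bc,\bar x)(0)=(c_0,0).
\end{equation}
Here $\eps^2\Pw(c)\ge0$ is the energy radiated per site. Section~\ref{sec:emission} computes the continuous function $\Pw$ from the linear response to a single impurity and from the spectrum of $\xi$.

\subsection{Main theorem and the time window}
\begin{assumption}[Medium]\label{ass:medium}
We have $|\xi_n|\le1$, and for every $j\in\Z$ the limit
\[
 R(j)=\lim_{N\to\infty}\frac1N\sum_{n=0}^{N-1}\xi_n\xi_{n+j}
\]
exists. By Herglotz's theorem, $R(j)=\int_{[0,2\pi)}e^{ijK}\dd\mu(K)$ for a finite positive measure $\mu$, symmetric on the circle.
\end{assumption}
Periodic and quasiperiodic sequences bounded by one satisfy this assumption. By Birkhoff's theorem, so does almost every realization of a stationary ergodic sequence bounded by one, with $R(j)=\mathbb E\,\xi_0\xi_j$. For independent, identically distributed variables with mean zero and variance $\sigma^2$, we have $\dd\mu=\sigma^2\dd K/2\pi$.

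Let $1<c_1<c_0$. We treat two cases.
\begin{itemize}
\item[(a)] $V$ is the Toda potential, $c_0$ is arbitrary, and $E(c_1)>\frac12E(c_0)$.
\item[(b)] $V'''(0)\ne0$, $c_0<c_V$, and $E(c_1)\ge(1-\delta_V)E(c_0)$. The constants $c_V>1$ and $\delta_V>0$ depend only on $V$ and are fixed in Section~\ref{sec:choice}.
\end{itemize}
If $\Pw>0$ on $[c_1,c_0]$, separation of variables gives a unique solution of \eqref{eq:effective} up to the time
\[
 S=\int_{c_1}^{c_0}\frac{E'(c)}{c\,\Pw(c)}\dd c
\]
at which $\bc=c_1$. Put $\norm f_{\beta,X}=\norm{e^{\beta(n-X)}f_n}_{\ell^2}$.

\begin{theorem}[Attenuation of speed and position]\label{thm:main}
Assume Assumption~\ref{ass:medium}, either \textup{(a)} or \textup{(b)}, and $\Pw>0$ on $[c_1,c_0]$. There are $\beta,C,\eps_0>0$ such that, for $0<\eps<\eps_0$ and $0\le t\le S\eps^{-2}$, the solution of \eqref{eq:chain}--\eqref{eq:data} has a decomposition $u(t)=Q_{c(t),X(t)}+v(t)$ with $C^1$ parameters and
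\begin{equation}\label{eq:main-radiation}
 \norm{v(t)}_{\beta,X(t)}\le C\eps,\qquad
 \big|H(v(t))-E(c_0)+E(c(t))\big|\le C\eps.
\end{equation}
Moreover,
\begin{equation}\label{eq:main-limit}
 \lim_{\eps\to0}\ \sup_{0\le t\le S\eps^{-2}}
 \Big(|c(t)-\bc(\eps^2t)|+|\eps^2X(t)-\bar x(\eps^2t)|\Big)=0.
\end{equation}
In case \textup{(a)}, the speed determined by the top eigenvalue of the Lax matrix differs from $c(t)$ by at most $C\eps$.
\end{theorem}

The next theorem verifies the positivity hypothesis in the models mentioned above. Let $\kappa=\kappa(c)>0$ be the root of $c=\kappa^{-1}\sinh\kappa$.

\begin{theorem}[The attenuation rate]\label{thm:rate}
\textup{(i)} For the Toda potential and $h=p^2/2$,
\begin{equation}\label{eq:toda-rate}
 \Pw(c)=2\pi^2\int_{(0,2\pi)}
 \frac{\sin^2\theta\,\sin^2(K/2)}{(1-c^{-1}\cos\theta)\,\sinh^2(\pi\sin\theta/\sinh\kappa)}\dd\mu(K),
\end{equation}
where $\theta\in(0,\pi)$ solves $2\theta-2c^{-1}\sin\theta=K$. Thus $\Pw(c)>0$ for every $c>1$ unless $\mu$ is concentrated at $0$.

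\textup{(ii)} Let $V'''(0)\ne0$, and let $h=p^2/2$ or $h=W(r)$ with $W''(0)\ne0$. If $\mu$ is not supported on a finite set, then $\Pw(c)>0$ for all $c$ sufficiently close to $1$.
\end{theorem}

Both theorems are proved in Section~\ref{sec:proof}. The model of \cite{HMWW} has $V=r^2/2+r^3/3$, $h=r^2/2$, and independent coefficients. It falls under (b) and (ii) after $V$ is modified outside a neighborhood of $0$ that the solution never leaves. For random media the convergence \eqref{eq:main-limit} is almost sure.

For the Toda chain with independent centered $\xi_n$ and $h=p^2/2$, the law reads
\begin{equation}\label{eq:toda-iid}
 \frac{\mathrm d\kappa}{\mathrm ds}=-\frac{\pi\sigma^2}{2\kappa\sinh\kappa}\int_0^\pi
 \frac{\sin^2\theta\,\sin^2(\theta-c^{-1}\sin\theta)}{\sinh^2(\pi\sin\theta/\sinh\kappa)}\dd\theta .
\end{equation}
The right side is asymptotic to $-\sigma^2\kappa^3/15$ as $\kappa\to0$. For the diatomic chain $\xi_n=(-1)^n$ we have $\mu=\delta_\pi$, and \eqref{eq:toda-rate} reduces to a single term.

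\subsection{The half-life and the choice of speed coordinate}
A wake that carries less energy than the Toda soliton cannot contain a Lax eigenvalue as large as that of the soliton. We convert this spectral gap into a decay estimate for the wake in the moving frame, with no smallness assumption on the wake.

Near the half-life, that estimate requires $\beta$ close to the decay rate $2\kappa$ of the profile. The equation for the geometric speed $c$ contains a quadratic term of size $\sum_ne^{-2\kappa|n-X|}|v_n|^2$. For $\beta>\kappa$, the bounds \eqref{eq:main-radiation} control this term only by $\eps^{2\kappa/\beta}$, which is too large to integrate up to time $\eps^{-2}$. We avoid it by an idea of Holmer and Zhang \cite{HZ}. For a KdV soliton under time-white noise, they measured speed by the Lax eigenvalue, which has no unperturbed drift, and estimated its coefficients by the one-sided weighted norm alone. Section~\ref{sec:spectral} carries this out in the presence of a large wake. In case (b) the weight can be taken small, and the geometric speed suffices.

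We do not prove the law for all slow times. After the half-life the wake has enough energy to form a faster soliton, and excluding this requires information on the wake that we do not have. We also obtain no rate of convergence in \eqref{eq:main-limit}.

\subsection{Solitons in random and periodic media}
Karpman and Maslov \cite{KM} derived soliton parameter equations from the variation of scattering data. Garnier \cite{G98} applied this method, under an adiabatic hypothesis, to nonlinear Schr\"odinger solitons in random media. Garnier and Abdullaev \cite{GA} treated the Toda chain with random masses and included the radiative loss. The prediction of an explicit deterministic law of the type \eqref{eq:toda-iid} is theirs. Our contribution is its proof.

Hupkes, McGinnis, Westdorp, and Wright \cite{HMWW} expanded the modulation system of the near-sonic FPUT wave to second order. They proved results on the terms of the expansion, derived the mean attenuation formally, and tested it numerically. McGinnis and Wright \cite{MW1,MW2} justified wave and KdV approximations in random chains on shorter time scales, on which the attenuation is not seen.

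For periodic chains, Okada, Watanabe, and Tanaca \cite{OWT} and Giardetti, Shapiro, Windle, and Wright \cite{GSWW} observed slow radiative decay. Faver and Hupkes \cite{FH} constructed traveling waves with nondecaying ripples for nearly equal masses. Wright \cite{W} proved attenuation in a simplified model with a wave of fixed speed and profile. We know of no earlier proof of an order-one attenuation law for an FPUT or Toda solitary wave in a random or periodic chain.

\subsection{Deterministic stability and spectral theory}
Pego and Weinstein \cite{PW} introduced exponentially weighted stability estimates for KdV solitons. Friesecke and Pego \cite{FP1,FP2,FP3,FP4} developed the lattice theory, including the chart used below, and proved linear stability of near-sonic waves. Mizumachi and Pego \cite{MP} proved it for all Toda solitons. Mizumachi \cite{M09} separated a slower nonlinear solution from the localized remainder and controlled it by a virial estimate. Lemma~\ref{lem:small-wake} and Proposition~\ref{prop:radiation} adapt these two devices. For Toda we use Flaschka's Lax pair \cite{F}, the Killip--Simon sum rule \cite{KS}, and the classical Marchenko equation \cite{T}.

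\subsection{Organization}
Sections~\ref{sec:setting} and~\ref{sec:chart} fix the norms and the chart. Section~\ref{sec:emission} constructs the emitted wave and $\Pw$. Sections~\ref{sec:wake} and~\ref{sec:radiation} bound the wake in the moving frame. Section~\ref{sec:spectral} compares the drift of the solution with that of a solution restarted from a pure wave. Section~\ref{sec:proof} sums the resulting energy losses. Appendix~\ref{app:toda} evaluates the emitted wave for Toda.

\subsection{Statement of use of AI}
This paper, including its proofs, was written by the AI model Claude. It has not been refereed, and no numerical computation is used in it.

\section{Setting and lattice preliminaries}\label{sec:setting}

\subsection{Solutions and the free chain}
We write $\norm\cdot$ and $\ip\cdot\cdot$ for the norm and pairing of $\ell^2$. The pairing is bilinear on complex sequences. Products and absolute values of sequences are taken sitewise. The positive constants $C,\gamma$ may change from line to line. They are independent of $\eps$, time, position, the sequence $\xi$, and the speed in the compact interval $I$ fixed below.

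Each sublevel set of $H$ is bounded in $\ell^2$, and on it $H(u)\asymp\norm u^2$ and $|H_1|\le C$. Since $H+\eps H_1$ is conserved, solutions with bounded initial energy are global for small $\eps$ and satisfy
\begin{equation}\label{eq:energy}
 |H(u(t))-H(u(0))|\le C\eps .
\end{equation}
The operator $J$ is bounded in every weighted $\ell^2$ space whose weight changes by a bounded factor between neighboring sites. Gronwall's inequality therefore applies, in all such norms, to solutions, to their differences, and to linearized equations.

The free flow $e^{tJ}$ is unitary on $\ell^2$. It is diagonalized by
\begin{equation}\label{eq:transform}
 \hat f(\theta)=\sum_n\big(f^p_ne^{2in\theta}-f^r_ne^{i(2n+1)\theta}\big),\qquad
 \widehat{e^{tJ}f}=e^{2it\sin\theta}\hat f,\qquad
 \norm f^2=\frac1\pi\int_0^\pi|\hat f|^2\dd\theta ,
\end{equation}
where $f$ is real in the last identity. Parseval's identity on the line $\operatorname{Im}\theta=-\nu/2$ gives, for $\nu$ in a bounded set,
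\begin{equation}\label{eq:free}
 \norm{e^{tJ}f}_{\nu,X}\le Ce^{2|t|\sinh(|\nu|/2)}\norm f_{\nu,X}.
\end{equation}

\subsection{The solitary waves}\label{sec:profiles}
For the Toda potential put $C_n=\cosh\kappa(n-X)$. The soliton $Q_{c,X}$ is
\begin{equation}\label{eq:toda-soliton}
 e^{-r_n}=\frac{C_{n+1}C_{n-1}}{C_n^2},\qquad
 p_n=\frac{\sinh^2\kappa}{C_nC_{n-1}},\qquad
 E(c)=\mathsf E(\kappa):=\sinh2\kappa-2\kappa .
\end{equation}
If $V'''(0)\ne0$, Friesecke and Pego \cite{FP1,FP2} construct $Q_c=(r_c,p_c)$ for $c>1$ close to $1$, with $E'(c)>0$. We use their asymptotics in the form recorded in \cite[(P1)--(P4)]{M13}. With $e=\sqrt{6(c-1)}$, the function $e^{-2}r_c(\cdot/e)$ converges as $e\to0$ to a nonzero multiple of $\sech^2$, and its image under $e\partial_e$ converges to zero, in exponentially weighted Sobolev norms. In particular $E(c)\asymp(c-1)^{3/2}$.

In both cases $Q_c(x)$ is $C^2$ in $(c,x)$. For each $\beta_1<2\kappa(c)$, its derivatives of order at most two are bounded by $Ce^{-\beta_1|x|}$ and depend continuously on the parameters in the corresponding norm. The traveling-wave equation is
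\begin{equation}\label{eq:tw}
 c\,\partial_XQ_{c,X}=JH'(Q_{c,X}).
\end{equation}

\subsection{Weighted norms}
We work on a compact speed interval $I=[c_-,c_+]$, with numbers
\begin{equation}\label{eq:weights}
 0<\alpha<1,\qquad 0<(1+\alpha)\beta<\beta_1<2\kappa(c_-).
\end{equation}
They are chosen in Section~\ref{sec:choice}. These inequalities imply $2\sinh(\beta/2)<\beta c_-$. By \eqref{eq:free}, free waves then decay exponentially in the norm $\norm\cdot_{\beta,ct}$ for $c\in I$. We also use the weaker norm
\[
 \norm f_{*,X}=\big\lVert\min\big(e^{\beta(n-X)},e^{(1+\alpha)\beta(n-X)}\big)f_n\big\rVert\le\norm f_{\beta,X},
\]
and omit the center $X$ when it is clear. Put $\omega(f)^2=\sum_ne^{-\beta_1|n-X|}|f_n|^2$. H\"older's inequality gives
\begin{gather}
 \norm{\,|f|^2}_*+\omega(f)^2\le2\norm f_\beta^{1+\alpha}\norm f^{1-\alpha},\qquad
 \omega(f)^2\le\norm f_\beta\norm f,\label{eq:holder}\\
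 \sum_ne^{-\beta_1|n-X|}|f_n|+\norm{e^{-\beta_1|n-X|}f_n}_\beta\le C\norm f_*.\label{eq:local}
\end{gather}
Thus quadratic terms gain a power in the norm $\norm\cdot_*$, even when $\norm f$ is not small.

\section{The one-sided symplectic chart}\label{sec:chart}

\subsection{Dual modes}
Write $Q=Q_{c,X}$, $\partial_1=\partial_X$, and $\partial_2=\partial_c$. Let $\eta_i$ be the solution of $J\eta_i=\partial_iQ$ that tends to zero as $n\to-\infty$. These sequences and their first parameter derivatives are bounded by $C\min(1,e^{\beta_1(n-X)})$. Their pairings are therefore continuous in $\norm\cdot_*$. By \eqref{eq:tw} we have $H'(Q)=c\eta_1$. Hence
\begin{gather}
 \ip{\partial_XQ}{\eta_1}=0,\qquad
 \ip{\partial_cQ}{\eta_1}=-\ip{\partial_XQ}{\eta_2}=E'(c)/c,\label{eq:gram}\\
 H''(Q)\partial_XQ=c\,\partial_X\eta_1,\qquad
 H''(Q)\partial_cQ=c\,\partial_X\eta_2+\eta_1.\label{eq:adjoint}
\end{gather}
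The orthogonality conditions of \cite{FP2} are
\begin{equation}\label{eq:orth}
 \ip v{\eta_1}=\ip v{\eta_2}=0 .
\end{equation}
Let $P$ be the projection onto the subspace \eqref{eq:orth} along the span of $\partial_XQ$ and $\partial_cQ$. It is well defined by \eqref{eq:gram}. Put $\Pi=1-P$.

\subsection{The linearized flow}
Let $Q(t)=Q_{c,ct}$, let $P(t)$ be the corresponding projection, and let $U(t,s)$ be the propagator of $\dot w=JH''(Q(t))w$. Other phases are obtained by shifting time. Put
\[
 \mathcal N(t)=J\big(H''(Q(t))-1\big).
\]
If $\dot w=JH''(Q(t))w+f$, then \eqref{eq:adjoint} gives
\begin{equation}\label{eq:pairings}
 \frac{\mathrm d}{\mathrm dt}\ip w{\eta_1}=\ip f{\eta_1},\qquad
 \frac{\mathrm d}{\mathrm dt}\ip w{\eta_2}=\ip f{\eta_2}-\ip w{\eta_1}.
\end{equation}
Also $\partial_XQ$ and $\partial_cQ+t\partial_XQ$ solve the homogeneous equation. Thus $P(t)U(t,s)=U(t,s)P(s)$.

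\begin{lemma}[Weighted decay]\label{lem:linear}
For the Toda potential let $0<\beta<2\kappa(c_-)$. For near-sonic waves let $\beta>0$ be sufficiently small, depending on $I$. Then
\begin{equation}\label{eq:decay}
 \norm{U(t,s)P(s)f}_{\beta,ct}\le Ce^{-\gamma(t-s)}\norm f_{\beta,cs},\qquad t\ge s,\quad c\in I.
\end{equation}
\end{lemma}
\begin{proof}
At a fixed speed, \eqref{eq:decay} is known for Toda with every weight in $(0,2\kappa(c))$; see \cite{MP} and \cite[Section~2]{M09}. For near-sonic waves it is known with some weight $\beta'\in(0,2\kappa(c))$ \cite{FP3,FP4}.

For a fixed weight the estimate is locally uniform in $c$. Indeed, choose $T$ such that $U(s+T,s)P(s)$ has norm at most $1/4$ for all $s$. This operator depends continuously on the speed and on the phase modulo one. Its norm is at most $1/2$ for nearby speeds, and we iterate.

It remains to lower the weight from $\beta'$ to any $\beta\in(0,\beta')$. Let $z(t)=e^{(t-s)J}P(s)f$ and $d(t)=U(t,s)P(s)f-z(t)$. By \eqref{eq:free}, $\norm z_\beta$ decays exponentially. The operators $\mathcal N$ and $\Pi$ are bounded from either weighted space to the other, since the profile decays at a rate larger than $\beta'$. The equation $\dot d=JH''(Q)d+\mathcal Nz$ with $d(s)=0$ shows that $\norm{Pd}_{\beta'}$ decays exponentially. So does $\norm{\Pi d}_{\beta'}$, because $\Pi d=-\Pi z$. Now write the equation as $\dot d=Jd+\mathcal N(d+z)$ and apply \eqref{eq:free} with weight $\beta$. All these bounds are proportional to $\norm f_{\beta,cs}$. A finite cover of $I$ completes the proof.
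\end{proof}

\subsection{Geometric parameters}
\begin{lemma}[Local chart]\label{lem:chart}
Let $c\in I$, and let $f=u-Q_{c,X}$ be small in $\norm\cdot_{*,X}$. There is a unique nearby pair $(c(u),X(u))$ at which $v(u)=u-Q_{c(u),X(u)}$ satisfies \eqref{eq:orth}. The pair is $C^1$ in $u$. For two such states,
\begin{gather}
 |c(u)-c(\tilde u)|+|X(u)-X(\tilde u)|+\norm{v(u)-v(\tilde u)}_*\le C\norm{u-\tilde u}_*,\label{eq:lipschitz}\\
 |v(u)_n-(Pf)_n|\le C\norm f_*^2\,e^{-\beta_1|n-X|}.\label{eq:chart-linear}
\end{gather}
\end{lemma}
\begin{proof}
The two constraints are affine in $u$ and $C^1$ in the parameters. At $f=0$ their parameter derivative is $-(\ip{\partial_jQ}{\eta_i})$, which is invertible by \eqref{eq:gram}. The implicit function theorem gives the chart and \eqref{eq:lipschitz}, uniformly because $I\times(\R/\Z)$ is compact. Expanding the constraints shows that the change of parameters equals the coordinate vector of $\Pi f$, up to $O(\norm f_*^2)$. Taylor's formula for the profile gives \eqref{eq:chart-linear}.
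\end{proof}

\section{The emitted wave and the closed coefficient}\label{sec:emission}

\subsection{Response to one impurity}
Fix $c\in I$ and $Q(t)=Q_{c,ct}$. By \eqref{eq:decay} and $\beta<\beta_1$,
\[
 \big|(\mathcal N(t)U(t,s)P(s)f)_n\big|\le Ce^{-\gamma|n-ct|}e^{-\gamma(t-s)}\norm f_{\beta,cs}.
\]
We may therefore define the outgoing free wave
\[
 \mathcal W(s)f=e^{-sJ}P(s)f+\int_s^\infty e^{-tJ}\mathcal N(t)U(t,s)P(s)f\dd t .
\]
Duhamel's formula gives
\begin{equation}\label{eq:wave-operator}
 \norm{e^{-tJ}U(t,s)P(s)f-\mathcal W(s)f}\le Ce^{-\gamma(t-s)}\norm f_{\beta,cs},\qquad
 \norm{\mathcal W(s)f}\le C\big(\norm f+\norm f_{\beta,cs}\big).
\end{equation}
Let $f_m(t)$ be $J$ applied to the gradient of $u\mapsto h(u_m)$ at $Q(t)$. Then $JH_1'(Q(t))=\sum_m\xi_mf_m(t)$. The sequence $f_m$ is supported in $|n-m|\le1$, and
\begin{equation}\label{eq:source}
 \norm{f_m(t)}+\norm{f_m(t)}_{\beta,ct}\le Ce^{-\gamma|m-ct|}.
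\end{equation}
The wave emitted by a unit impurity at $m$ is
\[
 y_{c,m}=\int_\R\mathcal W(s)f_m(s)\dd s,\qquad y_c=y_{c,0}.
\]
Advancing time by $m/c$ translates $Q$ by $m$ sites. Hence $y_{c,m}$ is the translate of $e^{-(m/c)J}y_c$ by $m$ sites, and
\begin{equation}\label{eq:phase}
 \hat y_{c,m}(\theta)=e^{imK_c(\theta)}\hat y_c(\theta),\qquad K_c(\theta)=2\theta-2c^{-1}\sin\theta .
\end{equation}
Since $c>1$, the function $K_c$ is a diffeomorphism from $[0,\pi]$ onto $[0,2\pi]$.

\begin{lemma}[Localization of the emitted wave]\label{lem:emitted}
Let $v^0(t)=\int_{-\infty}^tU(t,s)P(s)f_0(s)\dd s$. For sufficiently small $\nu>0$, the sequence $e^{\nu|n|}y_c$ is bounded in $\ell^2$ and continuous in $c\in I$, and
\[
 \lim_{t\to-\infty}\norm{e^{\nu|n|}v^0(t)}=0,\qquad
 \lim_{t\to+\infty}\norm{e^{\nu|n|}(v^0(t)-e^{tJ}y_c)}=0 .
\]
\end{lemma}
\begin{proof}
By \eqref{eq:decay} and \eqref{eq:source}, $\norm{v^0(t)}_{\beta,ct}\le Ce^{-\gamma|t|}$. Thus $g=Pf_0+\mathcal Nv^0$ satisfies $|g_n(t)|\le Ce^{-\gamma(|n|+|t|)}$. Duhamel's formula and Fubini's theorem give
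\[
 v^0(t)=\int_{-\infty}^te^{(t-s)J}g(s)\dd s,\qquad y_c=\int_\R e^{-sJ}g(s)\dd s .
\]
Apply \eqref{eq:free} with weights $\pm\nu$, where $2\sinh(\nu/2)<\gamma$. Continuity follows by dominated convergence.
\end{proof}

\subsection{Energy radiated per site}
Define
\begin{equation}\label{eq:Gamma}
 \Gamma_c(j)=\frac12\ip{y_{c,j}}{y_c}=\frac1{2\pi}\int_0^\pi|\hat y_c(\theta)|^2\cos\big(jK_c(\theta)\big)\dd\theta .
\end{equation}
This is even in $j$. For $j\ge0$, \eqref{eq:free} gives
\[
 |\Gamma_c(j)|\le\norm{y_{c,j}}_{-\nu,0}\norm{y_c}_{\nu,0}\le Ce^{-j(\nu-2c^{-1}\sinh(\nu/2))}.
\]
Taking $\nu$ small yields $|\Gamma_c(j)|\le Ce^{-\gamma|j|}$. In particular $c\mapsto\Gamma_c$ is continuous into $\ell^1$. The coefficient in \eqref{eq:effective} is
\begin{equation}\label{eq:P}
 \Pw(c)=\sum_j\Gamma_c(j)R(j)=\frac12\int_{[0,2\pi)}\big[d_c(K)+d_c(2\pi-K)\big]\dd\mu(K),
 \qquad d_c(K_c(\theta))=\frac{|\hat y_c(\theta)|^2}{K_c'(\theta)}.
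\end{equation}
The second equality holds because, by \eqref{eq:Gamma}, the $\Gamma_c(j)$ are the Fourier coefficients of the even part of $d_c$. Put
\[
 G_c(m)=\sum_j\Gamma_c(j)\xi_m\xi_{m+j}.
\]
These numbers are bounded, and their Ces\`aro mean over $m\ge0$ is $\Pw(c)$.

\begin{proposition}[Linear radiation in a window]\label{prop:linear-window}
Let $\tau=t_1-t_0\ge1$ and $w=\int_{t_0}^{t_1}U(t_1,s)P(s)JH_1'(Q(s))\dd s$. Then
\[
 \norm w\le C\sqrt\tau,\qquad
 \frac12\norm w^2=\sum_{ct_0\le m<ct_1}G_c(m)+O(\sqrt\tau).
\]
\end{proposition}
\begin{proof}
Let $A=\Z\cap[ct_0,ct_1)$. By \eqref{eq:wave-operator} and \eqref{eq:source}, with errors in $\ell^2$,
\[
 e^{-t_1J}w=\sum_m\xi_m\int_{t_0}^{t_1}\mathcal W(s)f_m(s)\dd s+O(1)=\sum_{m\in A}\xi_my_{c,m}+O(1).
\]
In the second step, the error for each $m$ is exponentially small in its distance to $\{ct_0,ct_1\}$. Half the squared norm of the last sum is
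\[
 \sum_{m,m'\in A}\xi_m\xi_{m'}\Gamma_c(m-m')=\sum_{m\in A}G_c(m)+O(1)=O(\tau).
\]
Both assertions follow.
\end{proof}

\subsection{A criterion for nonzero emission}
Put $\mathsf h(c)=\int_\R h(Q_c(x))\dd x$.
\begin{proposition}[First moment of the response]\label{prop:nonzero}
If $y_c=0$, then
\begin{equation}\label{eq:moment}
 c\,(\mathsf h/c)'\int p_c\dd x=E'(c)\int\partial_ph(Q_c)\dd x .
\end{equation}
Suppose $\int p_c\ne0$. Then $y_c\ne0$ for $h=p^2/2$, and $y_c\ne0$ for $h=W(r)$ whenever $(\mathsf h/c)'\ne0$.
\end{proposition}
\begin{proof}
The full response to the impurity is
\begin{equation}\label{eq:full-response}
 w^0(t)=\int_{-\infty}^tU(t,s)f_0(s)\dd s=v^0(t)+\alpha_1(t)\partial_XQ+\alpha_2(t)\partial_cQ .
\end{equation}
Let $h_0=h(Q_c(-X))$, evaluated at $X=ct$. Since $\ip{f_0}{\eta_i}=-\partial_ih_0$, equation \eqref{eq:pairings} gives $\ip{w^0}{\eta_1}=-h_0/c$ and
\[
 \lim_{t\to\infty}\ip{w^0}{\eta_2}=\int_\R\big(h_0/c-\partial_ch_0\big)\dd t=-(\mathsf h/c)'.
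\]
By \eqref{eq:gram}, both coefficients in \eqref{eq:full-response} decay exponentially as $t\to-\infty$. As $t\to+\infty$, $\alpha_2$ decays exponentially and $\alpha_1\to c(\mathsf h/c)'/E'$.

The sum $\sum_n(w^0)^p_n$ is constant, hence zero. Summation by parts then gives
\[
 \frac{\mathrm d}{\mathrm dt}\sum_nn(w^0)^r_n=-\partial_ph(Q_c(-ct)).
\]
The first moment of $(w^0)^r$ therefore tends to $-c^{-1}\int\partial_ph(Q_c)$. By \eqref{eq:tw}, the first moment of $\partial_XQ^r$ is $-c^{-1}\sum_nQ^p_n$. This sum is independent of $X$, so it equals $\int p_c$. If $y_c=0$, the moment of $v^0$ tends to zero by Lemma~\ref{lem:emitted}. This proves \eqref{eq:moment}.

For $h=W(r)$ the right side of \eqref{eq:moment} vanishes, which gives the last assertion. For $h=p^2/2$, write $p_c=-cq'$ with $q(-\infty)=0$, so that $r_c(x)=q(x+1)-q(x)$. The profile equation gives
\[
 \frac{\mathrm d}{\mathrm dc}\int V(r_c)=c\int p_c'\,\partial_cq=c\int p_c\,\partial_c(p_c/c)=\mathsf h'-2\mathsf h/c .
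\]
Hence $E'=2c(\mathsf h/c)'$. Then \eqref{eq:moment} reads $\frac12E'\int p_c=E'\int p_c$, which is impossible.
\end{proof}

\section{The Lax spectrum and propagation of the wake}\label{sec:wake}

In this section $z=(r,p)$ denotes a solution of the homogeneous chain $\dot z=JH'(z)$.

\subsection{The Lax matrix and the sum rule}
For Toda put $a_n=e^{-r_n/2}$ and
\[
 (L\psi)_n=a_n\psi_{n+1}+a_{n-1}\psi_{n-1}+p_n\psi_n,\qquad
 (B\psi)_n=\tfrac12(a_{n-1}\psi_{n-1}-a_n\psi_{n+1}).
\]
The homogeneous equation is $\dot L=[B,L]$ \cite{F}. For a state in $\ell^2$, the spectrum of $L$ outside $[-2,2]$ consists of simple eigenvalues $\pm2\cosh\kappa_j$.

Consider a half-line Jacobi matrix with off-diagonal entries $a_n$, diagonal entries $b_n$, and eigenvalues $\pm2\cosh\kappa_j$ outside $[-2,2]$. The $P_2$ sum rule of Killip and Simon \cite{KS}, with its nonnegative continuous-spectrum term discarded, states that
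\[
 \sum_j(\sinh2\kappa_j-2\kappa_j)\le\sum_n\Big(\frac12b_n^2+a_n^2-1-\log a_n^2\Big).
\]
Apply this to the compression of $L(u)$ to $[-N,\infty)$ and let $N\to\infty$. The min-max principle gives
\begin{equation}\label{eq:sum-rule}
 \sum_j\mathsf E(\kappa_j)\le H(u).
\end{equation}

At the soliton, define $(A\psi)_n=(C_{n-1}/C_n)^{1/2}\psi_n-(C_{n+1}/C_n)^{1/2}\psi_{n+1}$. Substitution of \eqref{eq:toda-soliton} gives
\begin{equation}\label{eq:darboux}
 2\cosh\kappa-L(Q)=A^*A,\qquad 2\cosh\kappa-L(0)=AA^*.
\end{equation}
Thus the only spectrum of $L(Q)$ outside $[-2,2]$ is the eigenvalue $2\cosh\kappa$. Its eigenvector is proportional to $(C_nC_{n-1})^{-1/2}$, and equality holds in \eqref{eq:sum-rule}.

\subsection{A Toda wake of arbitrary energy}
\begin{lemma}[Weighted growth above the spectrum]\label{lem:toda-wake}
Let $0<2\kappa'<\beta$. Every Toda solution with $H(z)\le\mathsf E(\kappa')$ satisfies
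\[
 \norm{z(t)}_{\beta,0}\le Ce^{2t\sinh(\beta/2)}\norm{z(0)}_{\beta,0},\qquad t\ge0,
\]
where $C$ depends only on $\kappa'$ and $\beta$.
\end{lemma}
\begin{proof}
Truncation of $z(0)$ decreases the energy and the weighted norm. By continuity of the flow in $\ell^2$ and Fatou's lemma, we may assume that $z(0)$ has finite support. Then $z(t)$ decays faster than every exponential, by Gronwall's inequality. We show that the weighted norm is equivalent to a norm of the reflection coefficient, which evolves linearly.

\emph{Step 1: the reflection coefficient.}
Let $0<|\zeta|\le e^{-\beta/2}$ and $\lambda=\zeta+\zeta^{-1}$. By \eqref{eq:sum-rule}, the spectrum of $L$ lies in $[-2\cosh\kappa',2\cosh\kappa']$. Hence $\norm{(L-\lambda)^{-1}}\le C$. Put $Y=L-L(0)$, $e_n=\zeta^{-n}$, and
\[
 \Psi=e-(L-\lambda)^{-1}Ye,\qquad \mathcal R(\zeta)=\frac{\ip e{Y\Psi}}{\zeta^{-1}-\zeta}.
\]
Then $L\Psi=\lambda\Psi$, and $\Psi$ is square summable near $-\infty$. The kernel of $(\lambda-L(0))^{-1}$ is $\zeta^{|n-m|}/(\zeta^{-1}-\zeta)$, and $\Psi=e+(\lambda-L(0))^{-1}Y\Psi$. It follows that
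\begin{equation}\label{eq:Psi-asymptotic}
 \Psi_n=\zeta^{-n}+\mathcal R(\zeta)\zeta^n+\text{a superexponentially small term},\qquad n\to+\infty .
\end{equation}
By the Lax equation, $\dot\Psi-B\Psi$ solves the same eigenvalue equation and is square summable near $-\infty$. It is therefore a multiple of $\Psi$. Comparing the coefficients of $\zeta^{-n}$ in \eqref{eq:Psi-asymptotic} identifies the multiple as $\frac12(\zeta^{-1}-\zeta)$. The coefficients of $\zeta^n$ then give $\dot{\mathcal R}=(\zeta^{-1}-\zeta)\mathcal R$.

On the circle $|\zeta|=e^{-\beta/2}$ write $\mathcal R=\sum_mF_m\zeta^{-m}$, and put $\norm{\mathcal R}^2=\sum_m|F_m|^2e^{\beta m}$. This is the mean square of $\mathcal R$ on the circle, so
\begin{equation}\label{eq:R-growth}
 \norm{\mathcal R(t)}\le e^{2t\sinh(\beta/2)}\norm{\mathcal R(0)}.
\end{equation}

\emph{Step 2: the upper bound.}
We have
\[
 (\zeta^{-1}-\zeta)\mathcal R=\sum_n\big(p_n\zeta^{-2n}+2(a_n-1)\zeta^{-2n-1}\big)-\ip{Ye}{(L-\lambda)^{-1}Ye}.
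\]
Parseval's identity bounds the root mean square of the sum by $C\norm z_{\beta,0}$. The last term is at most $C\norm z_{\beta/2,0}^2\le C\norm z\norm z_{\beta,0}$. Thus $\norm{\mathcal R}\le C\norm z_{\beta,0}$.

\emph{Step 3: the Marchenko equation.}
The Jost solution asymptotic to $\zeta^n$ at $+\infty$ has the form \cite[Chapter~10]{T}
\[
 \varphi_n(\zeta)=A_n^{-1}\zeta^nk_n(\zeta),\qquad
 A_n=\prod_{l\ge n}a_l,\qquad k_n(\zeta)=\sum_{j\ge0}k_{n,j}\zeta^j,\quad k_{n,0}=1.
\]
The function $k_n$ is entire because of the superexponential decay. The eigenvalue equation gives
\begin{equation}\label{eq:reconstruction}
 a_n^2=A_n^2/A_{n+1}^2,\qquad p_n=k_{n,1}-k_{n-1,1}.
\end{equation}
By \eqref{eq:Psi-asymptotic}, $\Psi=\varphi(1/\zeta)+\mathcal R\varphi(\zeta)$. Hence
\[
 A_n\zeta^n\Psi_n=k_n(1/\zeta)+\mathcal R(\zeta)\zeta^{2n}k_n(\zeta).
\]
The left side is analytic for $0<|\zeta|\le e^{-\beta/2}$. The Wronskian formula for the resolvent gives $\Psi_n\varphi_n=(\zeta^{-1}-\zeta)(\lambda-L)^{-1}_{nn}$, which tends to $1$ as $\zeta\to0$. The left side therefore extends to $\zeta=0$ with value $A_n^2$. Comparing coefficients of $\zeta^{-j}$ yields
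\begin{equation}\label{eq:marchenko}
 k_{n,j}+F_{2n+j}+\sum_{l\ge1}k_{n,l}F_{2n+l+j}=A_n^2\,\delta_{j0},\qquad j\ge0 .
\end{equation}

\emph{Step 4: the lower bound.}
If $\mathcal R=0$, then \eqref{eq:marchenko} and \eqref{eq:reconstruction} give $z=0$. Otherwise put $\delta_n=e^{-\beta n}\norm{\mathcal R}$, so that $\sum_{m\ge2n}|F_m|\le C\delta_n$. Fix a small constant $\delta$, and let $N$ be the least integer with $\delta_N\le\delta$. For $n\ge N$ the Hankel operator in \eqref{eq:marchenko} has norm at most $1/2$ on $\ell^2$. Consequently $\norm{(k_{n,j})_{j\ge1}}\le C\delta_n$, and
\[
 |k_{n,1}+F_{2n+1}|+|A_n^2-1-F_{2n}|\le C\delta_n^2 .
\]
By \eqref{eq:reconstruction}, $|z_n|\le C\sum_{j=-1}^2|F_{2n+j}|+C\delta_n^2$ for $n>N$. Since $\sum_{n>N}e^{2\beta n}\delta_n^4\le C\delta^2\norm{\mathcal R}^2$, these sites contribute at most $C\norm{\mathcal R}^2$ to $\norm z_{\beta,0}^2$. For the other sites we use only the energy bound and the minimality of $N$:
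\[
 \sum_{n\le N}e^{2\beta n}|z_n|^2\le e^{2\beta N}\norm z^2\le C\delta^{-2}\norm{\mathcal R}^2 .
\]
Thus $\norm z_{\beta,0}\le C\norm{\mathcal R}$. Combine this with Step 2 and \eqref{eq:R-growth}.
\end{proof}

\subsection{A wake of small energy in a general chain}
\begin{lemma}[Weighted energy inequality]\label{lem:small-wake}
There is $C_V$, depending only on $V$, such that for $0<\beta\le1$ and $H(z)\le E_*\le1$,
\[
 \norm{z(t)}_{\beta,0}\le C_Ve^{bt}\norm{z(0)}_{\beta,0},\qquad t\ge0,\qquad
 b=2\sinh(\beta/2)\big(1+C_VE_*^{2/3}\big).
\]
\end{lemma}
\begin{proof}
Put $\varrho_n=e^{\beta(n+1/2)}r_n$, $\pi_n=e^{\beta n}p_n$, and
\[
 \mathcal H=\sum_n\Big(\tfrac12\pi_n^2+e^{\beta(2n+1)}V(r_n)\Big)\asymp\norm z_{\beta,0}^2 .
\]
Summation by parts gives
\[
 \dot{\mathcal H}=-2\sinh(\beta/2)\sum_ne^{\beta(n+1/2)}V'(r_n)(\pi_n+\pi_{n+1}).
\]
With $(\nabla\varrho)_n=\varrho_{n+1}-\varrho_n$, the quadratic part satisfies
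\begin{align*}
 -\sum_n\varrho_n(\pi_n+\pi_{n+1})
 &=\norm\varrho^2+\norm\pi^2-\frac12\sum_n\big[(\varrho_n+\pi_n)^2+(\varrho_n+\pi_{n+1})^2\big]\\
 &\le\norm\varrho^2+\norm\pi^2-\frac14\norm{\nabla\varrho}^2 .
\end{align*}
Replacing $V'(r)$ by $r$, and $\norm\varrho^2+\norm\pi^2$ by $2\mathcal H$, costs at most $C\norm r\norm\varrho_\infty\mathcal H^{1/2}$. Since $\norm\varrho_\infty^2\le2\norm\varrho\norm{\nabla\varrho}$, this is bounded by
\[
 CE_*^{1/2}\mathcal H^{3/4}\norm{\nabla\varrho}^{1/2}\le\tfrac14\norm{\nabla\varrho}^2+CE_*^{2/3}\mathcal H .
\]
Hence $\dot{\mathcal H}\le2b\mathcal H$.
\end{proof}

\subsection{Choice of the speed interval and the weight}\label{sec:choice}
We now choose $I$, with $[c_1,c_0]$ in its interior, and numbers $E_*,\beta,\beta_1,\alpha$. They will satisfy \eqref{eq:weights}, \eqref{eq:decay}, and
\begin{gather}
 E(c_+)-E(c_-)<E_*,\label{eq:budget}\\
 \norm{z(t)}_{\beta,X+ct}\le Ce^{-\gamma t}\norm{z(0)}_{\beta,X}
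 \qquad\text{if }H(z)\le E_*,\ c\in I,\ t\ge0 .\label{eq:wake}
\end{gather}

In case (a), take $I$ so close to $[c_1,c_0]$ that $E(c_+)<2E(c_-)$. Choose $\kappa'<\kappa(c_-)$ such that $E_*=\mathsf E(\kappa')$ satisfies \eqref{eq:budget}. Then take $2\kappa'<\beta<\beta_1<2\kappa(c_-)$ and $\alpha$ small. Lemma~\ref{lem:toda-wake} gives \eqref{eq:wake}.

In case (b), choose $c_V$ so that the results of Section~\ref{sec:profiles} and Lemma~\ref{lem:linear} apply on $(1,c_V)$, with $E\le1$ there. For $\delta_V\le1/4$ take
\[
 E(c_-)=(1-2\delta_V)E(c_0),\qquad E(c_+)\le(1+\delta_V)E(c_0),\qquad E_*=4\delta_VE(c_0),
\]
with $c_0<c_+<c_V$. Since $E(c)\asymp(c-1)^{3/2}$, we have $E_*^{2/3}\le C\delta_V^{2/3}(c_--1)$ with $C$ depending only on $V$. Fix $\delta_V$ so small that $1+C_VE_*^{2/3}<c_-$. Lemma~\ref{lem:small-wake} then gives \eqref{eq:wake} for all small $\beta$. Fix $\beta_1<2\kappa(c_-)$ and $\alpha=1/2$, and take $\beta$ so small that also \eqref{eq:decay} holds and $3\beta<\beta_1$.

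\section{Weighted radiation and continuation of the chart}\label{sec:radiation}

\begin{proposition}[Uniform radiation bound]\label{prop:radiation}
For small $\eps$, let $u$ solve \eqref{eq:chain} with $u(0)=Q_{c(0),X(0)}$ and $c(0)\in I$. The decomposition of Lemma~\ref{lem:chart} continues as long as $c(t)\in I$, and satisfies
\[
 \norm{v(t)}_{\beta,X(t)}\le C\eps,\qquad |H(v(t))-E(c(0))+E(c(t))|\le C\eps .
\]
\end{proposition}
\begin{proof}
\emph{Step 1: a fixed time interval.}
Fix $T\ge1$. Consider data $u(0)=Q_{c,X}+v_0$ with $c\in I$, $Pv_0=v_0$, $H(v_0)\le E_*$, and $\rho=\norm{v_0}_{\beta,X}\le1$. Let $Q(t)=Q_{c,X+ct}$, let $U$ be the propagator along it, and center all norms at $X+ct$. We claim that for $0\le t\le T$,
\begin{equation}\label{eq:step}
 \norm{u(t)-Q(t)}_\beta\le Ce^{-\gamma t}\rho+C_T(\rho^{1+\alpha}+\eps),
\end{equation}
with $C,\gamma$ independent of $T$.

Let $z$ solve the homogeneous nonlinear chain with $z(0)=v_0$. Put $z_1=e^{tJ}v_0$ and $w=U(t,0)v_0-z_1$. Then $\dot w=JH''(Q)w+\mathcal Nz_1$ and $w(0)=0$. Also $z-z_1$ solves the free equation with the source $J(H'(z)-z)$, and $|H'(z)-z|\le C|z|^2$. Gronwall's inequality and \eqref{eq:holder} give
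\[
 \norm z_\beta+\norm{z_1}_\beta+\norm w_\beta+\norm w\le C_T\rho,\qquad
 \norm{z-z_1}_*\le C_T\rho^{1+\alpha}.
\]
The sum $\tilde u=Q+z+w$ satisfies $\dot{\tilde u}=JH'(\tilde u)-J\mathcal F$, where
\begin{align*}
 \mathcal F={}&\big[H'(Q+z+w)-H'(Q+z)-H''(Q)w\big]\\
 &+\big[H'(Q+z)-H'(Q)-H'(z)-(H''(Q)-1)z\big]+(H''(Q)-1)(z-z_1).
\end{align*}
All the sequences involved are bounded, and $H''(0)=1$. Taylor's formula gives, at each site,
\[
 |\mathcal F|\le C_T\big(|w|(|z|+|w|)+|Q||z|^2+|Q||z-z_1|\big).
\]
We have $\norm w_\infty+\norm{\,|Q||z|\,}_\infty\le C_T\rho$. Using \eqref{eq:local} for the last term, we obtain $\norm{\mathcal F}_\beta\le C_T\rho^{1+\alpha}$. Since $\norm{H_1'(u)}_\beta\le C\norm u_\beta\le C_T$, Gronwall's inequality gives $\norm{u-\tilde u}_\beta\le C_T(\rho^{1+\alpha}+\eps)$. Finally, $z$, $z_1$, and $U(t,0)v_0$ are each bounded by $Ce^{-\gamma t}\rho$ in the weighted norm, by \eqref{eq:wake}, \eqref{eq:free}, and \eqref{eq:decay}. This proves \eqref{eq:step}.

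\emph{Step 2: iteration.}
By Lemma~\ref{lem:chart}, the radiation $v(t)$ obeys the bound \eqref{eq:step} with larger constants, provided $\rho$ and $\eps$ are small. Choose $T$ large and then $\rho_0$ small, so that
\[
 \norm{v(T)}_{\beta,X(T)}\le\tfrac12\rho+C_1\eps\qquad\text{for }\rho\le\rho_0 .
\]
To repeat the step we need the energy hypothesis. At each site, the energy density of $Q+v$ differs from the sum of those of $Q$ and $v$ by $O(|Q||v|)$. By \eqref{eq:energy} and \eqref{eq:local},
\[
 H(v(t))=E(c(0))-E(c(t))+O\big(\eps+\norm{v(t)}_\beta\big).
\]
This is at most $E_*$ by \eqref{eq:budget}, if $c(t)\in I$ and the error is small. Induction gives $\norm{v(kT)}_\beta\le2C_1\eps$ as long as the speed remains in $I$. Estimate \eqref{eq:step} covers the intermediate times.
\end{proof}

\section{Spectral speed and localized coefficients}\label{sec:spectral}

\subsection{The eigenvalue in the presence of a large wake}
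In case (a), write the top eigenvalue of $L(u)$ as $\lambda(u)=2\cosh\kappa(u)$, and let $\psi$ be a normalized eigenvector. The spectral speed is $\kappa(u)^{-1}\sinh\kappa(u)$. We work with the corresponding energy
\[
 \Lambda(u)=\mathsf E(\kappa(u)),\qquad \frac{\mathrm d\Lambda}{\mathrm d\lambda}=2\sinh\kappa(u).
\]
Since $\ip\psi{[B,L]\psi}=0$, solutions of \eqref{eq:chain} satisfy exactly
\begin{equation}\label{eq:spectral-drift}
 \frac{\mathrm d}{\mathrm dt}\Lambda(u)=\eps\Phi(u),\qquad
 \Phi(u)=2\sinh\kappa(u)\,\ip\psi{Z(u)\psi},\qquad Z(u)=DL(u)[JH_1'(u)].
\end{equation}
The matrix $Z(u)$ is symmetric and tridiagonal. Each entry is a smooth function of $u$ at neighboring sites, with bounds independent of $\xi$.

\begin{lemma}[Localized expansion]\label{lem:spectral}
In case \textup{(a)} there is $\delta_0>0$ with the following property. Let $Q=Q_{c,X}$ with $c\in I$, and let $u=Q+f$ satisfy $H(u)\le E(c_+)+\delta_0$ and $\norm f_{\beta,X}\le\delta_0$. Then
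\[
 \Lambda(u)=E(c)+\ip{H'(Q)}f+O(\omega(f)^2),\qquad
 \Phi(u)=\Phi(Q)+\ell(f)+O(\omega(f)^2),
\]
where $\ell$ is linear, depends only on $Q$, $h$, and $\xi$, and satisfies $|\ell(f)|\le C\norm f_{*,X}$.
\end{lemma}
\begin{proof}
Write $\omega=\omega(f)$, which is small by \eqref{eq:holder}. Let $\lambda_0$ and $\psi_0$ be the eigenvalue and normalized eigenvector of $L(Q)$. Then $|\psi_{0,n}|\le Ce^{-\kappa|n-X|}$, with $\kappa=\kappa(c)>\beta_1/2$. The matrix $Y=L(u)-L(Q)$ need not be small, but $\norm{Y\psi_0}\le C\omega$. Hence $L(u)$ has an eigenvalue $\lambda$ within $C\omega$ of $\lambda_0$. By \eqref{eq:sum-rule} and \eqref{eq:budget}, every other eigenvalue has
\[
 \mathsf E(\kappa_j)\le E(c_+)-E(c_-)+\delta_0+C\omega\le\mathsf E(\kappa').
\]
Thus $\lambda$ is the top eigenvalue, and it is uniformly separated from the rest of the spectrum. The spectral theorem bounds the angle between $\psi_0$ and the eigenvector by $C\omega$. With a suitable sign,
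\[
 \psi=(1+O(\omega^2))\psi_0+\phi,\qquad\phi\perp\psi_0,\qquad\norm\phi\le C\omega .
\]
Pairing the eigenvalue equation with $\psi_0$ gives
\begin{equation}\label{eq:eigenvalue}
 \lambda-\lambda_0=\ip{\psi_0}{Y\psi_0}+O(\omega^2).
\end{equation}

Let $\mathcal G$ be the inverse of $L(Q)-\lambda_0$ on $\psi_0^\perp$, extended by zero, and put $\chi=\mathcal GZ(Q)\psi_0$. Then $\chi$ is bounded in $\ell^2$. Since $L(Q)-L(0)$ decays at the rate $2\kappa$, the equation for $\chi$ gives $(L(0)-\lambda_0)\chi=O(e^{-\kappa|n-X|})$. The free resolvent kernel is a multiple of $e^{-\kappa|n-m|}$. Therefore $|\chi_n|\le Ce^{-\beta_1|n-X|/2}$ and $\norm{Y\chi}\le C\omega$. From $\phi=\mathcal G[(\lambda-\lambda_0)\phi-Y\psi]$ we obtain
\[
 \ip{Z(Q)\psi_0}\phi=-\ip\chi{Y\psi_0}+O(\omega^2).
\]
Also $\norm{(Z(u)-Z(Q))\psi_0}\le C\omega$. Consequently
\begin{equation}\label{eq:Z-expansion}
 \ip\psi{Z(u)\psi}=\ip{\psi_0}{Z(u)\psi_0}-2\ip\chi{Y\psi_0}+O(\omega^2).
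\end{equation}

In \eqref{eq:eigenvalue} and \eqref{eq:Z-expansion}, replace $Y$ and $Z(u)-Z(Q)$ by their linear parts in $f$. The error is $O(\omega^2)$. Each linear term is bounded by $C\sum_ne^{-\beta_1|n-X|}|f_n|$, hence both by $C\norm f_*$ and by $C\omega$. This proves the expansion of $\Phi$, and an expansion of $\Lambda$ with linear term $D\Lambda(Q)f$. Finally $H-\Lambda\ge0$ by \eqref{eq:sum-rule}, with equality at $Q$. Thus $D\Lambda(Q)=H'(Q)$.
\end{proof}

In case (b) we put $\Lambda(u)=E(c(u))$. Since $H'(Q)=c\eta_1$, in both cases the decomposition \eqref{eq:orth} satisfies
\begin{equation}\label{eq:transfer}
 |\Lambda(u)-E(c(u))|\le C\norm{v(u)}_\beta\norm{v(u)}.
\end{equation}

\subsection{Comparison with a restarted solution}
Fix a compact interval $I_0$ in the interior of $I$, with $[c_1,c_0]$ in the interior of $I_0$. Let $u$ solve \eqref{eq:chain}--\eqref{eq:data}, and suppose $c(t)\in I_0$ for $t\le t_0$. Fix $\tau\ge1$ and put $t_1=t_0+\tau$. Define the frozen wave
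\[
 Q^0(t)=Q_{c(t_0),X^0(t)},\qquad X^0(t)=X(t_0)+c(t_0)(t-t_0).
\]
Let $u^\sharp$ solve \eqref{eq:chain} with $u^\sharp(t_0)=Q^0(t_0)$. Thus $u^\sharp$ is obtained by deleting the wake at time $t_0$. A superscript $\sharp$ marks its chart variables. On $[t_0,t_1]$ we center all norms at $X^0(t)$. The notation $o_\tau$ refers to $\eps\to0$ with $\tau$ fixed, uniformly in $t_0$.

By Proposition~\ref{prop:radiation} and Gronwall's inequality,
\begin{equation}\label{eq:window-crude}
 \norm{u-Q^0}_\beta+\norm{u^\sharp-Q^0}_\beta+\norm{u^\sharp-Q^0}\le C_\tau\eps .
\end{equation}
The parameters of both solutions are therefore within $C_\tau\eps$ of $(c(t_0),X^0(t))$. For small $\eps$, Proposition~\ref{prop:radiation} applies to both throughout the window. It gives $\norm v_\beta+\norm{v^\sharp}_\beta\le C\eps$, with $C$ independent of $\tau$.

\begin{proposition}[Loss of memory of the wake]\label{prop:memory}
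Put $D(t)=\norm{u(t)-u^\sharp(t)}_*$. On $[t_0,t_1]$,
\begin{gather}
 D(t)\le C\eps e^{-\gamma(t-t_0)}+C_\tau\eps^{1+\alpha},\label{eq:D}\\
 \Big|\frac{\mathrm d}{\mathrm dt}\big(\Lambda(u)-\Lambda(u^\sharp)\big)\Big|\le C\eps D(t)+o_\tau(\eps^2).\label{eq:drift-difference}
\end{gather}
\end{proposition}
\begin{proof}
Let $U$ be the propagator along $Q^0$. The difference $u-u^\sharp-U(t,t_0)v(t_0)$ vanishes at $t_0$. It solves the linearized equation with the source $J\mathcal F$, where
\[
 |\mathcal F|\le C\big(|u-Q^0|^2+|u^\sharp-Q^0|^2+\eps|u-u^\sharp|\big).
\]
By \eqref{eq:holder} and \eqref{eq:window-crude}, $\norm{\mathcal F}_*\le C_\tau\eps^{1+\alpha}$. Gronwall's inequality and \eqref{eq:decay} prove \eqref{eq:D}.

In case (a), apply Lemma~\ref{lem:spectral} at $Q^0(t)$ to both solutions. This gives
\[
 \Phi(u)-\Phi(u^\sharp)=\ell(u-u^\sharp)+O(C_\tau\eps^{1+\alpha}),
\]
and \eqref{eq:drift-difference} follows from \eqref{eq:spectral-drift}.

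In case (b), let $Q=Q_{c(t),X(t)}$ and $N=H'(u)-H'(Q)-H''(Q)v$. Differentiating \eqref{eq:orth} and using \eqref{eq:adjoint} gives
\[
 M\binom{\dot X-c}{\dot c}=b,\qquad
 M_{ij}=\ip{\partial_jQ}{\eta_i}-\ip v{\partial_j\eta_i},\qquad
 b_i=-\ip{N+\eps H_1'(u)}{\partial_iQ}.
\]
The matrix $M$ has a bounded inverse. Because $3\beta<\beta_1$, we have
\[
 \sum_ne^{-\beta_1|n-X|}|f_n||g_n|\le C\norm f_\beta\norm g_* .
\]
Now $|N|\le C|v|^2$ and
\[
 |N-N^\sharp|\le C(|v|+|v^\sharp|)|v-v^\sharp|+C|v^\sharp|^2|Q-Q^\sharp|.
\]
Together with \eqref{eq:lipschitz}, these bounds give $|b|+|b^\sharp|\le C\eps$ and $|b-b^\sharp|\le C\eps D$. Uniform continuity of $\partial_j\eta_i$ in the parameters gives $|M-M^\sharp|\le CD+o_\tau(\eps)$. Since $\frac{\mathrm d}{\mathrm dt}\Lambda(u)=E'(c)(M^{-1}b)_2$, estimate \eqref{eq:drift-difference} follows.
\end{proof}

\section{Energy balance and proof of the main theorem}\label{sec:proof}

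\subsection{The loss in one window}
Define
\[
 \mathscr E(t)=\Lambda(u(t))+\eps H_1(Q_{c(t),X(t)}).
\]
The second term removes the reversible exchange of energy with the medium, which is of order $\eps$. By \eqref{eq:transfer} and Proposition~\ref{prop:radiation}, $\mathscr E(t)=E(c(t))+O(\eps)$.

\begin{proposition}[Deterministic energy loss]\label{prop:window}
Under the hypotheses of Proposition~\ref{prop:memory},
\begin{equation}\label{eq:window}
 \mathscr E(t_1)-\mathscr E(t_0)=-\eps^2\sum_{X(t_0)\le m<X(t_1)}G_{c(t_0)}(m)+O(\eps^2\sqrt\tau)+o_\tau(\eps^2).
\end{equation}
\end{proposition}
\begin{proof}
Let $\mathscr E^\sharp$ be the same quantity for $u^\sharp$. The two solutions have the same parameters at $t_0$. At $t_1$ their parameters differ by $O(D(t_1))$, by \eqref{eq:lipschitz}. Integrating \eqref{eq:drift-difference} and using \eqref{eq:D} gives
\[
 \mathscr E(t_1)-\mathscr E(t_0)=\mathscr E^\sharp(t_1)-\mathscr E^\sharp(t_0)+O(\eps^2)+o_\tau(\eps^2).
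\]

The restarted solution is within $C_\tau\eps$ of $Q^0$ in both $\norm\cdot$ and $\norm\cdot_\beta$. Hence, in both norms,
\[
 u^\sharp(t_1)-Q^0(t_1)=\eps\int_{t_0}^{t_1}U(t_1,s)JH_1'(Q^0(s))\dd s+O(C_\tau\eps^2).
\]
By \eqref{eq:chart-linear}, $v^\sharp:=v^\sharp(t_1)=\eps w+O(C_\tau\eps^2)$ in $\ell^2$. Here $w$ is the vector in Proposition~\ref{prop:linear-window}, after a shift of time. In particular $\norm{v^\sharp}\le C\eps\sqrt\tau+C_\tau\eps^2$.

The conserved energy $H+\eps H_1$ of $u^\sharp$ equals $\mathscr E^\sharp(t_0)$. Expand it at time $t_1$ around $Q^\sharp$. The term $\ip{H'(Q^\sharp)}{v^\sharp}$ vanishes by \eqref{eq:orth}. The terms $\ip{(H''(Q^\sharp)-1)v^\sharp}{v^\sharp}$ and $\Lambda(u^\sharp)-E(c^\sharp)$ are bounded by $C\norm{v^\sharp}_\beta\norm{v^\sharp}$, by \eqref{eq:holder} and \eqref{eq:transfer}. The term $\eps\ip{H_1'(Q^\sharp)}{v^\sharp}$ is $O(\eps^2)$. The remaining terms are $O(C_\tau\eps^3)$. Therefore
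\[
 \mathscr E^\sharp(t_0)=\mathscr E^\sharp(t_1)+\tfrac12\eps^2\norm w^2+O(\eps^2\sqrt\tau)+O(C_\tau\eps^3).
\]
Apply Proposition~\ref{prop:linear-window}. Replacing $X^0(t_1)$ by $X(t_1)$ changes the sum by at most one term.
\end{proof}

\subsection{Passage to the slow time}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t_\eps$ be the smaller of $S\eps^{-2}$ and the first time at which $c(t)$ reaches the boundary of $I_0$. Sum \eqref{eq:window} over the windows with endpoints $t_k=k\tau$. There are at most $S\eps^{-2}/\tau$ complete windows before $t_\eps$. Within each window, the speed and the quantity $X(t)-X^0(t)$ vary by $O(C_\tau\eps)$. Uniformly for $t\le t_\eps$, we obtain
\begin{align}
 E(c(t))-E(c_0)&=-\eps^2\sum_{t_{k+1}\le t}\ \sum_{X(t_k)\le m<X(t_{k+1})}G_{c(t_k)}(m)+O(\tau^{-1/2})+o_\tau(1),\label{eq:summed}\\
 \eps^2X(t)&=\eps^2\int_0^tc(t')\dd t'+o_\tau(1).\label{eq:position}
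\end{align}
Let $\tau=\tau(\eps)\to\infty$ so slowly that $\eps^2\tau$ and all these errors tend to zero.

Put $c^\eps(s)=c(\min(\eps^{-2}s,t_\eps))$ and $x^\eps(s)=\eps^2X(\min(\eps^{-2}s,t_\eps))$ for $0\le s\le S$. Since $G$ is bounded and $E'>0$, these functions are uniformly Lipschitz up to an error $o(1)$. Every sequence $\eps\to0$ therefore has a subsequence along which they converge uniformly to Lipschitz functions $c^*,x^*$, and along which $\eps^2t_\eps\to s_*$. By \eqref{eq:position}, $x^*(s)=\int_0^sc^*$ for $s\le s_*$.

For fixed $c$ and $0\le x<x'$, Assumption~\ref{ass:medium} and the summability of $\Gamma_c$ give
\[
 \eps^2\sum_{x\le\eps^2m<x'}G_c(m)\longrightarrow(x'-x)\Pw(c).
\]
Also $|G_c(m)-G_{c'}(m)|\le\norm{\Gamma_c-\Gamma_{c'}}_{\ell^1}$. Divide $[0,s]$ into short intervals, and on each of them replace $c(t_k)$ in \eqref{eq:summed} by one value of $c^*$. Let $\eps\to0$ and then refine the partition. This gives
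\[
 E(c^*(s))-E(c_0)=-\int_0^sc^*\Pw(c^*)\dd s',\qquad 0\le s\le s_* .
\]
Since $\Pw>0$ on $[c_1,c_0]$, separation of variables shows that $(c^*,x^*)=(\bc,\bar x)$ on $[0,s_*]$. The range of $\bc$ lies in the interior of $I_0$. Hence $t_\eps=S\eps^{-2}$ for all small $\eps$ in the subsequence. The original sequence was arbitrary, so this equality holds for all small $\eps$, and \eqref{eq:main-limit} follows. Proposition~\ref{prop:radiation} gives \eqref{eq:main-radiation}, and \eqref{eq:transfer} gives the statement on the spectral speed.
\end{proof}

\subsection{Evaluation and positivity of the rate}
\begin{proof}[Proof of Theorem~\ref{thm:rate}]
For (i), insert \eqref{eq:toda-amplitude} below into \eqref{eq:P}. The density $d_c$ vanishes at $0$ and $2\pi$ and is positive in between. The symmetry of $\mu$ gives \eqref{eq:toda-rate}.

For (ii), use the asymptotics of Section~\ref{sec:profiles}. For $c$ near $1$ they give $\int p_c=-c\int r_c\ne0$. If $h=W(r)$ and $W''(0)\ne0$, they also give $\mathsf h=(w_0+o(1))e^3$ and $\partial_e\mathsf h=(3w_0+o(1))e^2$ with $w_0\ne0$. Hence $(\mathsf h/c)'\ne0$. Proposition~\ref{prop:nonzero} shows that $y_c\ne0$ for both choices of $h$. By Lemma~\ref{lem:emitted}, $\hat y_c$ is analytic near the real axis, so it has finitely many zeros in $[0,\pi]$. The integrand in \eqref{eq:P} is therefore positive outside a finite set.
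\end{proof}

\appendix
\section{An explicit formula for the Toda emission amplitude}\label{app:toda}
We prove that, for the Toda potential and $h=p^2/2$,
\begin{equation}\label{eq:toda-amplitude}
 |\hat y_c(\theta)|=\frac{2\pi\sin\theta\,\sin(\theta-c^{-1}\sin\theta)}{\sinh(\pi\sin\theta/\sinh\kappa)},\qquad 0<\theta<\pi .
\end{equation}
The method is the usual pairing with squared eigenfunctions. Let $X=ct$, $g_n=e^{i(n\theta-t\sin\theta)}$, and
\[
 \Psi_n=\frac{C_{n-1}g_n-C_ng_{n-1}}{\sqrt{2(\cosh\kappa-\cos\theta)\,C_nC_{n-1}}}.
\]
This is a multiple of $A^*g$, so $L\Psi=2\cos\theta\,\Psi$ by \eqref{eq:darboux}. As $n\to\pm\infty$, the ratio $\Psi_n/g_n$ tends to constants of modulus one. The sequence $\dot\Psi-B\Psi$ solves the same eigenvalue equation and tends to zero at $+\infty$. Since $L(Q)-L(0)$ has summable entries and $|2\cos\theta|<2$, it vanishes identically.

For $w\in\ell^1$ put
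\[
 \mathcal A_t[w]=\ip\Psi{DL(Q)[w]\Psi}=\sum_n\big(w^p_n\Psi_n^2-w^r_na_n\Psi_n\Psi_{n+1}\big).
\]
Suppose $\dot w=JH''(Q)w+f$. Linearizing the Lax equation shows that $Y=DL(Q)[w]$ satisfies
\[
 \dot Y=[B,Y]+[DB(Q)[w],L]+DL(Q)[f].
\]
The first commutator cancels the contribution of $\dot\Psi=B\Psi$. The second has zero pairing with $\Psi$. Thus $\frac{\mathrm d}{\mathrm dt}\mathcal A_t[w]=\mathcal A_t[f]$. In particular $\mathcal A_t[\partial_XQ]$ is constant. Advancing $t$ by $1/c$ multiplies it by $e^{iK_c(\theta)}\ne1$, so it is zero.

Apply this identity to the response \eqref{eq:full-response}, which tends to zero in $\ell^1$ as $t\to-\infty$. By Lemma~\ref{lem:emitted}, $\mathcal A_t[w^0]-\mathcal A_t[e^{tJ}y_c]\to0$ as $t\to+\infty$. In $\mathcal A_t[e^{tJ}y_c]$ we may replace $\Psi$ and $a$ by their asymptotics at $-\infty$. The error is at most $C\norm{e^{tJ}y_c}_{\nu,ct}$, which tends to zero for small $\nu$. By \eqref{eq:transform}, the limit is $\hat y_c(\theta)$ times a constant of modulus one. On the other hand, summation by parts gives $\mathcal A_t[f_0]=-2p_0\Psi_0(B\Psi)_0=-p_0\,\partial_t\Psi_0^2$. Therefore
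\begin{equation}\label{eq:golden-rule}
 |\hat y_c(\theta)|=\Big|\int_\R\dot p_0\,\Psi_0^2\dd t\Big| .
\end{equation}

To evaluate the integral, set
\[
 x=t\sinh\kappa+\frac\kappa2,\quad T_\pm=\tanh\Big(x\pm\frac\kappa2\Big),\quad\Delta=T_+-T_-,\quad
 k=\frac{2\sin\theta}{\sinh\kappa},\quad\varphi=\frac{k\kappa}2=\frac{\sin\theta}c .
\]
Then $p_0=\Delta\sinh\kappa$. Up to a constant of modulus one,
\[
 \Psi_0^2=\frac{e^{-ikx}\,\Xi(x)}{2(\cosh\kappa-\cos\theta)},\qquad
 \Xi=2\cos\theta\cosh\kappa-2+\sinh\kappa\,(e^{i\theta}T_--e^{-i\theta}T_+).
\]
Write $\mathsf F[f]=\int fe^{-ikx}\dd x$ and $\Sigma=\mathsf F[\sech^2]=\pi k/\sinh(\pi k/2)$. Then
\[
 \mathsf F[T_\pm']=e^{\pm i\varphi}\Sigma,\qquad
 \mathsf F[T_\pm T_\pm']=-\frac{ik}2e^{\pm i\varphi}\Sigma,\qquad
 \mathsf F[\Delta]=\frac{2\sin\varphi}k\Sigma .
\]
The addition formula $T_+T_-=1-\Delta\coth\kappa$ gives $T_\pm'T_\mp=\pm(\Delta/\sinh^2\kappa-T_\pm'\coth\kappa)$. Hence
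\[
 \sinh\kappa\,\mathsf F[\Delta'T_-]=\Sigma\Omega,\qquad
 \sinh\kappa\,\mathsf F[\Delta'T_+]=\Sigma\overline\Omega,\qquad
 \Omega=\frac{\sin\varphi}{\sin\theta}-e^{i\varphi}\cosh\kappa+ie^{-i\varphi}\sin\theta .
\]
It follows that
\[
 \mathsf F[\Delta'\Xi]=2i\Sigma\big[(2\cos\theta\cosh\kappa-2)\sin\varphi+\operatorname{Im}(e^{i\theta}\Omega)\big]
 =-2i\Sigma(\cosh\kappa-\cos\theta)\sin(\theta-\varphi).
\]
By \eqref{eq:golden-rule}, $|\hat y_c(\theta)|=\Sigma\sinh\kappa\,\sin(\theta-\varphi)$. This is \eqref{eq:toda-amplitude}.

\begin{thebibliography}{99}
\bibitem{FH} T.~E. Faver and H.~J. Hupkes, \emph{Micropteron traveling waves in diatomic Fermi--Pasta--Ulam--Tsingou lattices under the equal mass limit}, Phys. D 410 (2020), 132538.
\bibitem{F} H. Flaschka, \emph{The Toda lattice. II. Existence of integrals}, Phys. Rev. B 9 (1974), 1924--1925.
\bibitem{FP1} G. Friesecke and R.~L. Pego, \emph{Solitary waves on FPU lattices: I. Qualitative properties, renormalization and continuum limit}, Nonlinearity 12 (1999), 1601--1627.
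\bibitem{FP2} G. Friesecke and R.~L. Pego, \emph{Solitary waves on FPU lattices: II. Linear implies nonlinear stability}, Nonlinearity 15 (2002), 1343--1359.
\bibitem{FP3} G. Friesecke and R.~L. Pego, \emph{Solitary waves on Fermi--Pasta--Ulam lattices: III. Howland-type Floquet theory}, Nonlinearity 17 (2004), 207--227.
\bibitem{FP4} G. Friesecke and R.~L. Pego, \emph{Solitary waves on Fermi--Pasta--Ulam lattices: IV. Proof of stability at low energy}, Nonlinearity 17 (2004), 229--251.
\bibitem{G98} J. Garnier, \emph{Asymptotic transmission of solitons through random media}, SIAM J. Appl. Math. 58 (1998), 1969--1995.
\bibitem{GA} J. Garnier and F.~Kh. Abdullaev, \emph{Soliton dynamics in a random Toda chain}, Phys. Rev. E 67 (2003), 026609.
\bibitem{GSWW} N. Giardetti, A. Shapiro, S. Windle, and J.~D. Wright, \emph{Metastability of solitary waves in diatomic FPUT lattices}, Math. Eng. 1 (2019), 419--433.
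\bibitem{HZ} J. Holmer and K.~Z. Zhang, \emph{A closed speed--position SDE for KdV solitons under multiplicative noise}, arXiv:2611.37818.
\bibitem{HMWW} H.~J. Hupkes, J.~A. McGinnis, R.~W.~S. Westdorp, and J.~D. Wright, \emph{Radiating solitary waves in an FPUT lattice with random coefficients}, arXiv:2509.20165.
\bibitem{KM} V.~I. Karpman and E.~M. Maslov, \emph{Perturbation theory for solitons}, Sov. Phys. JETP 46 (1977), 281--291.
\bibitem{KS} R. Killip and B. Simon, \emph{Sum rules for Jacobi matrices and their applications to spectral theory}, Ann. of Math. 158 (2003), 253--321.
\bibitem{MW1} J.~A. McGinnis and J.~D. Wright, \emph{Using random walks to establish wavelike behavior in an FPUT system with random coefficients}, arXiv:2104.00463.
\bibitem{MW2} J.~A. McGinnis and J.~D. Wright, \emph{Approximation of (some) FPUT lattices by KdV equations}, arXiv:2308.06115.
\bibitem{M09} T. Mizumachi, \emph{Asymptotic stability of lattice solitons in the energy space}, Comm. Math. Phys. 288 (2009), 125--144; arXiv:0711.2134.
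\bibitem{M13} T. Mizumachi, \emph{Asymptotic stability of $N$-solitary waves of the FPU lattices}, Arch. Ration. Mech. Anal. 207 (2013), 393--457; arXiv:0906.1320.
\bibitem{MP} T. Mizumachi and R.~L. Pego, \emph{Asymptotic stability of Toda lattice solitons}, Nonlinearity 21 (2008), 2099--2111.
\bibitem{OWT} Y. Okada, S. Watanabe, and H. Tanaca, \emph{Solitary wave in periodic nonlinear lattice}, J. Phys. Soc. Japan 59 (1990), 2647--2658.
\bibitem{PW} R.~L. Pego and M.~I. Weinstein, \emph{Asymptotic stability of solitary waves}, Comm. Math. Phys. 164 (1994), 305--349.
\bibitem{T} G. Teschl, \emph{Jacobi Operators and Completely Integrable Nonlinear Lattices}, Math. Surveys Monogr. 72, Amer. Math. Soc., 2000.
\bibitem{W} J.~D. Wright, \emph{A simple model of radiating solitary waves}, arXiv:2202.06339.
\end{thebibliography}
\end{document}
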